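\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}

\title[Boundedness of logCY pairs over a bounded base]{Boundedness of log Calabi--Yau pairs with fixed index over a bounded base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

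\begin{document}

\begin{abstract}
Fix $d$ and $l$, and consider projective varieties $X$ of dimension $d$ carrying a klt pair $(X,B)$ with $-l(K_X+B)$ Cartier and nef. We prove that a set of such varieties is bounded if and only if the bases of their maximal rationally connected fibrations are bounded. Rational connectedness is not assumed, and no flops are needed. This follows from the boundedness of rationally connected log Calabi--Yau fibrations of fixed index over a bounded base. For rationally connected $X$ we also bound the degree of $X$ over an arbitrary field of characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\Cc$, except in Theorem~\ref{thm field}.

Fano varieties of a given dimension with $\epsilon$-lc singularities are bounded \cite{Bir19,Bir21a}. This fails when the anticanonical divisor is only nef, as K3 surfaces show. M\textsuperscript{c}Kernan and Prokhorov \cite[Conjecture~3.9]{MP04} predicted that boundedness survives for rationally connected varieties with an $\epsilon$-lc pair $(X,B)$ such that $-(K_X+B)$ is nef. Their prediction is contained in the case $\dim Z=0$ of the following conjecture of Han and Jiang. The terminology is recalled in \S\ref{sec prelim}.

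\begin{conj}[{\cite[Conjecture~1.5]{HJ22}}]\label{conj HJ}
Let $d,r$ be positive integers and let $\epsilon>0$. The base-polarized fibrations $\pi\colon X\to(Z,A)$ with the following properties form a bounded set:
\begin{enumerate}
\item $\dim X=d$ and $\pi$ is rationally connected;
\item $X$ carries an $\epsilon$-lc g-pair $(X,B+\bM)$ with $K_X+B+\bM_X\sim_\Rr\pi^*L$;
\item $A^{\dim Z}\le r$ and $A-L$ is ample.
\end{enumerate}
\end{conj}

The surface case of the prediction in \cite{MP04} is a theorem of Alexeev \cite{Ale94}. Birkar, Di Cerbo and Svaldi \cite{BDCS24} obtained boundedness modulo flops for threefolds, and in all dimensions when $l(K_X+B)\sim0$ for a fixed $l$. Han and Jiang obtained it when $-l(K_X+B)$ is Cartier and nef, together with a relative version \cite[Theorems~1.2 and~1.4]{HJ22}. For $\dim Z=0$, Birkar \cite[Theorems~1.6 and~1.7]{Bir23} removed the assumption on the index, still up to isomorphism in codimension one.

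Two recent papers reach actual boundedness. F.~Xu \cite[Theorem~1.4]{Xu26} proves it for rationally connected klt pairs with $l(K_X+B)\sim0$, using the existence of good minimal models. H.~Zhu \cite{Zhu26}, improving on \cite{JJZ25}, proves it for log Calabi--Yau fibrations over a bounded base when a bounded polarization of the general fiber is part of the data.

Our main theorem removes from \cite[Theorem~1.2]{HJ22} both the hypothesis of rational connectedness and the flops. If $(X,B)$ is klt and $-(K_X+B)$ is nef, then the maximal rationally connected fibration of $X$ is represented by an equidimensional morphism $X\to R(X)$ onto a Calabi--Yau variety with canonical singularities (Proposition~\ref{prop mrc}). We call $R(X)$ the \emph{rational quotient} of $X$.

\begin{thm}\label{thm main}
Let $d,l$ be positive integers, and let $\mathcal P$ be a set of normal projective varieties $X$ of dimension $d$, each having a $\Qq$-divisor $B\ge0$ such that
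\begin{enumerate}
\item $(X,B)$ is klt, and
\item $-l(K_X+B)$ is a nef Cartier divisor.
\end{enumerate}
Then $\mathcal P$ is bounded if and only if $\{R(X)\mid X\in\mathcal P\}$ is bounded.
\end{thm}

So the Calabi--Yau base is the only source of unboundedness. The condition on $R(X)$ is automatic when $\dim R(X)\le1$, and in particular when $X$ is rationally connected. We deduce Theorem~\ref{thm main} from the next statement, in which the base is arbitrary. Its hypotheses are implied by those of \cite[Theorem~1.4]{HJ22}, where the conclusion is boundedness in codimension one.

\begin{thm}\label{thm rel}
Let $d,l,r$ be positive integers. The base-polarized fibrations $\pi\colon X\to(Z,A)$ with the following properties form a bounded set:
\begin{enumerate}
\item $\dim X=d$ and $\pi$ is rationally connected;
\item $X$ carries a klt g-pair $(X,B+\bM)$;
\item $l(K_X+B+\bM_X)$ is Cartier and $l\bM$ is b-Cartier;
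\item $A^{\dim Z}\le r$ and $\pi^*A-(K_X+B+\bM_X)$ is nef.
\end{enumerate}
\end{thm}

With the help of \cite{Bir23}, the assumption on the Cartier index can be dropped in the setting of the conjecture.

\begin{cor}\label{cor conj}
For every positive integer $l$, Conjecture~\ref{conj HJ} holds for the g-pairs such that $lB$ is integral and $l\bM$ is b-Cartier.
\end{cor}

No polarization of the fibers is given in these statements, so the proof has to produce one. It does so over any field.

\begin{thm}\label{thm field}
For all positive integers $d,l$ there is an integer $v$ with the following property. Let $X$ be a projective variety over a field $k$ of characteristic zero. Assume that $X_{\bar k}$ is normal and rationally connected of dimension $d$, and that it carries a klt pair $(X_{\bar k},B)$ with $-l(K_{X_{\bar k}}+B)$ Cartier and nef. Then $X$ has a very ample line bundle of degree at most $v$ defined over $k$.
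\end{thm}

This is not a formal consequence of boundedness over $\bar k$. Curves of genus one are geometrically bounded, but their degrees over $k$ are not.

The proofs in \cite{BDCS24,HJ22,Bir23} pass to a Mori fiber space and lose the variety $X$ on the way. We remember $X$ by an ample divisor $H$, and we prove by induction that \emph{every} ample divisor is a non-negative combination of nef Cartier divisors whose sum has bounded degree (Theorem~\ref{thm dec}). The pseudo-effective threshold of $K_X+tH$ expresses $H$ through $-K_X$, exceptional divisors, and an ample divisor on a variety of smaller dimension. This threshold is familiar from the Sarkisov program, and $K_X$-negative contractions are also used to control cones of divisors in \cite{Tot10,Xu26}.

It follows that $X$ is the ample model of a point in a fixed polytope of adjoint divisors on a bounded variety. That point may be arbitrarily close to the boundary of the big cone, where nef adjoint divisors of g-pairs need not be semiample. So Shokurov's geography of models \cite{SC11} does not spread out from the generic fiber of a family in the usual way. We solve this by showing that a failure of nefness is always visible on a subvariety of bounded degree (Proposition~\ref{prop nef}). The proof cuts down lc centers in the manner of Angehrn--Siu and Kawamata.

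We do not prove Conjecture~\ref{conj HJ} for arbitrary coefficients. The denominators are needed in Theorem~\ref{thm descent}, which puts the moduli part in a family. Also, we quote the existence of minimal models (Theorem~\ref{thm mm}), which in dimension at least $5$ we take from the recent preprint \cite{OAI26}. The abundance conjecture is not used.

\section{Preliminaries}\label{sec prelim}

We follow the conventions of \cite[\S2]{HJ22}. A \emph{fibration} is a surjective morphism with connected fibers between normal projective varieties. It is \emph{rationally connected} if its general fibers are. A \emph{base-polarized fibration} $X\to(Z,A)$ is a fibration together with a very ample divisor $A$ on $Z$. All divisors on a point are zero. A birational map is a \emph{birational contraction} if its inverse contracts no divisor.

\subsection{Divisors and models}\label{sec div}
For $\Rr$-Cartier divisors $D,D'$ on birational projective varieties, we write $D\preceq D'$ if the difference $D'-D$ of their pullbacks to a common resolution is pseudo-effective. Then $\vol(D)\le\vol(D')$. Let $F,G$ be nef Cartier divisors in dimension $e$, with $F$ big. Siu's inequality \cite[Theorem~2.2.15]{Laz04} gives
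\begin{equation}\label{eq siu}
F^{e-1}\cdot G\le c\quad\Longrightarrow\quad G\preceq(ec+1)F .
\end{equation}

Let $L$ be an $\Rr$-Cartier divisor on $W$, let $\phi\colon W\dashrightarrow X$ be a birational contraction of normal projective varieties, and let $\alpha\colon U\to W$, $\beta\colon U\to X$ be a common resolution. We say that $\phi$ is \emph{$L$-non-positive} if $\phi_*L$ is $\Rr$-Cartier and $\alpha^*L\ge\beta^*\phi_*L$. If moreover $\phi_*L$ is nef, then $\phi$ is a \emph{weak minimal model} of $L$, and we call $\beta^*\phi_*L$ the \emph{positive part} of $L$. By the negativity lemma, all weak minimal models of $L$ give the same positive part.

\subsection{Singularities of g-pairs}\label{sec gpair}
A \emph{g-pair} $(X,B+\bM)$ \cite{BZ16} consists of a normal projective variety $X$, an $\Rr$-divisor $B\ge0$, and a b-divisor $\bM$ that descends to a nef $\Rr$-divisor on some model, such that the \emph{adjoint divisor} $K_X+B+\bM_X$ is $\Rr$-Cartier. We write $a(E,X,B+\bM)$ for log discrepancies, $\Nklt$ and $\Nlc$ for the non-klt and non-lc loci, and $\overline D$ for the b-divisor defined by pulling back $D$.

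If $G$ is an ample $\Rr$-divisor, then $\bM+\overline G$ is nef and big on a resolution. Writing it as a general ample divisor plus a small effective one, we find $\Delta\ge0$ with
\begin{equation}\label{eq pert}
K_X+\Delta\sim_\Rr K_X+B+\bM_X+G,\qquad \Nklt(X,\Delta)=\Nklt(X,B+\bM).
\end{equation}
Hence the cone and contraction theorems hold for klt g-pairs. Letting $G$ tend to $0$, we also see that a curve $C$ of least degree in a negative extremal ray satisfies $(K_X+B+\bM_X)\cdot C\ge-2\dim X$.

Every klt g-pair has a \emph{terminal model}, by which we mean a birational morphism $\widetilde X\to X$ from a $\Qq$-factorial terminal variety on which the crepant boundary $\widetilde B$ is effective. Indeed, take a small $\Qq$-factorialization $X_1$ and a terminalization of $(X_1,0)$ \cite[Corollary~1.4.3]{BCHM10}, and note that $a(E,X,B+\bM)\le a(E,X_1,0)$.

A fibration $X\to Z$ is \emph{of Fano type} if $-K_X$ is big over $Z$ and $K_X+B+\bM_X\equiv_Z0$ for some klt g-pair. In this case relatively nef divisors are relatively semiample, and relatively big divisors have ample models over $Z$. Also, a Cartier divisor that is numerically trivial over $Z$ is linearly equivalent to the pullback of a Cartier divisor.

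We need three facts about pairs with arbitrary singularities. An \emph{lc center} is the center of a divisor of log discrepancy $0$ that is not contained in the non-lc locus.

\begin{thm}[{\cite[Theorems~1.1 and~9.1]{Fuj11}, \cite[Theorem~1.1]{FH23}}]\label{thm nonlc}
Let $V$ be a normal projective variety and let $\Delta\ge0$ be an $\Rr$-divisor such that $K_V+\Delta$ is $\Rr$-Cartier.
\begin{enumerate}
\item Suppose that a projective morphism $V\to V'$ contracts some curve but no curve of $\Nlc(V,\Delta)$, and that $-(K_V+\Delta)$ is ample over $V'$. Then some contracted curve $C$ satisfies $-(K_V+\Delta)\cdot C\le2\dim V$.
\item Outside $\Nlc(V,\Delta)$, an intersection of lc centers is a union of lc centers.
\item The normalization of an lc center $S$ carries a g-pair whose adjoint divisor is $\Rr$-linearly equivalent to the pullback of $K_V+\Delta$. Its non-klt locus maps into the union of $\Nlc(V,\Delta)$ and the lc centers that do not contain $S$.
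\end{enumerate}
\end{thm}

\subsection{Log Calabi--Yau fibrations}

\begin{defn}
A \emph{$(d,r,l)$-fibration} $(X,B+\bM)\to(Z,A)$ consists of a klt g-pair of dimension at most $d$ and a rationally connected base-polarized fibration $\pi\colon X\to(Z,A)$, such that $A^{\dim Z}\le r$, $l\bM$ is b-Cartier, and
\[
l(K_X+B+\bM_X)\sim l\pi^*A .
\]
\end{defn}

All log discrepancies of such a g-pair are positive multiples of $1/l$. Let $Y$ be a normal projective variety birational to $X$ over $Z$. If the crepant boundary $B_Y$ is effective, then $(Y,B_Y+\bM)\to(Z,A)$ is again a $(d,r,l)$-fibration. This applies to terminal models and to birational contractions over $Z$.

We use the canonical bundle formula in the following form. The last sentence is the version of \cite[Theorem~1.1]{Bir23} for g-pairs, which is proved in the same paper.

\begin{thm}[{\cite[Proposition~3.3 and Corollary~3.4]{HJ22}}]\label{thm cbf}
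Given $d$ and $l$, there is a multiple $l'$ of $l$ with the following property. Let $(X,B+\bM)$ be a klt g-pair of dimension at most $d$ with $lB$ integral and $l\bM$ b-Cartier. Let $g\colon X\to T$ be a fibration with $\dim T>0$, such that either
\begin{enumerate}
\item $g$ is of Fano type and $K_X+B+\bM_X\sim_{\Qq,T}0$, or
\item $g$ is rationally connected and $l(K_X+B+\bM_X)\sim_T0$.
\end{enumerate}
Then there is a klt g-pair $(T,D+\bN)$ such that $l'\bN$ is b-Cartier and
\[
l'(K_X+B+\bM_X)\sim l'g^*(K_T+D+\bN_T).
\]
In case \textup{(1)}, $D$ is the discriminant, and if $(X,B+\bM)$ is $\epsilon$-lc then $(T,D+\bN)$ is $\delta$-lc for some $\delta=\delta(d,\epsilon)>0$.
\end{thm}

\subsection{Boundedness}
A set of varieties, or of base-polarized fibrations, is \emph{bounded} if all its members occur as fibers of one projective family of finite type. For fibrations $\pi\colon X\to(Z,A)$ it is enough to find very ample divisors $G$ on $X$ of bounded degree with $G-\pi^*A$ ample \cite[Lemma~2.8]{HJ22}. On a bounded set of varieties that carry klt pairs, the Cartier indices of all $\Qq$-Cartier Weil divisors are bounded \cite{HJ25}. The next two theorems are due to Birkar.

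\begin{thm}[{\cite[Theorems~2.2 and~2.3]{Bir18}, see \cite[Theorem~3.1]{HJ22}}]\label{thm ft}
Given $d,r,\epsilon$, there is $r'$ with the following property. Let $(X,B+\bM)$ be an $\epsilon$-lc g-pair of dimension at most $d$, and let $\pi\colon X\to(Z,A)$ be a base-polarized fibration of Fano type. Assume that $K_X+B+\bM_X\sim_\Rr\pi^*L$, that $A-L$ is ample, and that $A^{\dim Z}\le r$. Then there is a very ample divisor $G$ on $X$ such that $G^{\dim X}\le r'$ and $G-\pi^*A$ is ample.
\end{thm}

\begin{thm}[{\cite[Theorem~1.5]{Bir21b}}]\label{thm descent}
Given $d,l,v$, there is $v'$ with the following property. Let $(Y,B+\sum\mu_j\bM_j)$ be an lc g-pair of dimension $d$, where $lB$ is integral, the $l\mu_j$ are positive integers, and the $\bM_j$ are b-nef and b-Cartier. Assume that its adjoint divisor is big of volume at most $v$. Then there are a log smooth projective pair $(W,\Sigma)$ with $\Sigma$ reduced, a birational map $W\dashrightarrow Y$, and a very ample divisor $G$ on $W$, such that
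\begin{enumerate}
\item $\Sigma$ contains the exceptional divisors of $W\dashrightarrow Y$ and the support of the strict transform of $B$;
\item every $\bM_j$ descends to $W$;
\item $G^d$, $\Sigma\cdot G^{d-1}$ and all $\bM_{j,W}\cdot G^{d-1}$ are at most $v'$.
\end{enumerate}
\end{thm}

\subsection{Minimal models}

\begin{thm}\label{thm mm}
Let $(X,B+\bM)$ be a $\Qq$-factorial klt g-pair, where $\bM$ is a non-negative real combination of b-nef b-Cartier b-divisors. Then some $(K_X+B+\bM_X)$-MMP terminates.
\end{thm}

The case where the adjoint divisor is not pseudo-effective is \cite[Lemma~4.4]{BZ16}. In the other case the statement follows from the existence of minimal models for smooth varieties, by \cite{LT22}, \cite[Theorem~A]{TX24} and \cite[Theorem~4.1]{HL22}. That existence is classical up to dimension $4$ and is proved in general in \cite{OAI26}; see also \cite{HW26}. (Its relative form follows by compactifying and adding the pullback of a sufficiently ample divisor.)

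Let $W$ be a $\Qq$-factorial projective variety of dimension $d$. Fix a reduced divisor $\Sigma$ and b-nef b-Cartier b-divisors $\mathbf P_1,\dots,\mathbf P_k$. A point $q=(\Delta,a_1,\dots,a_k)$, with $\Delta\ge0$ supported in $\Sigma$ and $a_j\ge0$, defines a g-pair with adjoint divisor
\[
L_q=K_W+\Delta+\textstyle\sum_j a_j\mathbf P_{j,W}.
\]
The following lemma is Shokurov's geography of models, cf.\ \cite{SC11,HL22}. We include the argument because no bigness is assumed.

\begin{lem}\label{lem geo}
Let $\cQ$ be a rational polytope of points defining klt g-pairs. Then the set of $q\in\cQ$ with $L_q$ pseudo-effective is a finite union of rational polytopes, on each of which the divisors $L_q$ have a common $\Qq$-factorial weak minimal model.
\end{lem}

\begin{proof}
For a birational contraction $\phi\colon W\dashrightarrow X$ with $X$ $\Qq$-factorial, let $\cQ_\phi$ be the set of $q\in\cQ$ such that $\phi$ is a weak minimal model of $L_q$. This is a rational polytope. Indeed, non-positivity defines a rational polytope whose points give klt g-pairs on $X$. Let $u$ run through its vertices. To each extremal ray of $X$ that is negative for some $\phi_*L_u$, attach the vector $(\phi_*L_u\cdot C)_u$, where $C$ is a curve of least degree in the ray. The entries are at least $-2d$ and have a common denominator. By Dickson's lemma, finitely many of these rays suffice to test nefness.

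We cover the pseudo-effective locus by finitely many $\cQ_\phi$, by induction on $\dim\cQ$. By compactness we may work near a point $q_0$ with $L_{q_0}$ pseudo-effective. The steps of a terminating $L_{q_0}$-MMP are $L_q$-negative for $q$ near $q_0$. So after shrinking $\cQ$ we may assume that $L_{q_0}$ is nef. By the first paragraph, $L_{q_0}=\sum c_iD_i$ with $c_i>0$ and $D_i$ nef and Cartier. Choose $t_0\in(0,1)$ with $2dt_0<(1-t_0)\min c_i$.

Let $q''=(1-t)q_0+tq'$ with $q'\in\cQ$ and $0<t\le t_0$. An $L_{q''}$-negative extremal ray is $L_{q'}$-negative, so by the length bound it is trivial on every $D_i$. The $D_i$ stay nef and Cartier after the corresponding step, so the same holds throughout an $L_{q''}$-MMP. By Theorem~\ref{thm mm} there are now two possibilities: either no point of $(q_0,q'']$ is pseudo-effective, or all points of $[q_0,q'']$ have a common weak minimal model.

Let $\cQ'\subset q_0+\frac{t_0}{2}(\cQ-q_0)$ be a rational polytope that is a neighborhood of $q_0$ in $\cQ$. By induction, finitely many $\cQ_\phi$ cover the pseudo-effective points of its relative boundary. A pseudo-effective point of $\cQ'\setminus\{q_0\}$ lies on a segment $(q_0,q]$ with $q$ in this boundary. Then the second possibility holds for $q''=2q-q_0$. So $q$ lies in one of our $\cQ_\phi$, and the positive part of $L_q$ is the average of the positive parts of $L_{q_0}$ and $L_{q''}$. Both are nef, so both are numerically trivial over the target of $\phi$. By the negativity lemma $q_0\in\cQ_\phi$, and hence $[q_0,q]\subset\cQ_\phi$.
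\end{proof}

\section{Proofs of main theorems}

\subsection{Nef adjoint divisors in families}

\begin{prop}\label{prop nef}
Given $d$ and $v$, there is $v'$ with the following property. Let $(X,B+\bM)$ be a klt g-pair of dimension $d$, and let $N$ be a Cartier divisor with $K_X+B+\bM_X\equiv aN$ for some $0<a\le1$. Let $G$ be a very ample divisor such that $G^d\le v$ and $G-N$ is nef. If $N$ is not nef, then there is a subvariety $V\subset X$ of $G$-degree at most $v'$ such that $N|_V$ is not pseudo-effective.
\end{prop}

\begin{proof}
Choose $0<e_0<1$ such that $aN+e_0G$ is not nef. By \eqref{eq pert} there is a klt pair $(X,\Delta_0)$ with $K_X+\Delta_0\equiv aN+e_0G$. Let $X\to X'$ be the contraction of a negative extremal ray $R$. A curve on a variety finite over $X$ is called an \emph{$R$-curve} if it maps to a point of $X'$. We keep the names $N$ and $G$ for their pullbacks, so $N\cdot C\le-1$ for every $R$-curve $C$.

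Starting from $V_0=X$, we construct normal projective varieties $V_j$ of decreasing dimension, finite over $X$, and divisors $\Delta_j\ge0$ on them, such that
\begin{enumerate}
\item[(a)] $V_j$ contains an $R$-curve, but $\Nklt(V_j,\Delta_j)$ does not;
\item[(b)] $K_{V_j}+\Delta_j\equiv c_jN+e_jG$, where $c_j,e_j\ge0$, $c_j+e_j\le2+9dj$, and $c_jN+e_jG$ is negative on $R$;
\item[(c)] the $G$-degree of $V_j$ is bounded in terms of $d$ and $v$.
\end{enumerate}
We stop when $N$ is not pseudo-effective on $V_j$, and take for $V$ the image of $V_j$. By (a), this happens at the latest when $\dim V_j=1$.

Assume then that $N$ is pseudo-effective on $V_j$. Choose $0<\eta<1$ such that $\frac12N+\eta G$ is negative on $R$, and an effective divisor $\Theta\sim_\Rr N+\eta G$ on $V_j$. Every $R$-curve $C$ satisfies $\Theta\cdot C<-\frac12$, and so
\[
-(K_{V_j}+\Delta_j+4d\,\Theta)\cdot C>2d .
\]
By Theorem~\ref{thm nonlc}(1), applied over $X'$, the locus $\Nlc(V_j,\Delta_j+4d\,\Theta)$ contains an $R$-curve. Hence there is a smallest $t\in(0,4d]$ such that $\Nklt(V_j,\Delta_j+t\Theta)$ contains an $R$-curve.

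The non-lc locus of $(V_j,\Delta_j+t\Theta)$ lies in $\Nklt(V_j,\Delta_j+t'\Theta)$ for $t'$ slightly less than $t$, so it contains no $R$-curve. Therefore some lc center contains an $R$-curve. Let $S$ be minimal among these, and let $V_{j+1}$ be its normalization. If $S'\not\supset S$ is another lc center, then $S\cap S'$ contains no $R$-curve, by Theorem~\ref{thm nonlc}(2) and minimality. So Theorem~\ref{thm nonlc}(3), followed by \eqref{eq pert} with a small multiple of $G$, gives a divisor $\Delta_{j+1}$ satisfying (a) and (b).

It remains to bound the degree of $S$. Take $m\ge2$ such that $\mathcal I_S(mG)$ is globally generated, and let $G'$ be the divisor of a general section. Put $\Delta'=\Delta_j+t'\Theta+\frac1mG'$ with $t'$ slightly less than $t$. Then
\[
\Nklt(V_j,\Delta')=S\cup\Nklt(V_j,\Delta_j+t'\Theta).
\]
The second set contains no $R$-curve, so $S$ is an irreducible component of this union. Put $k=4+9d(j+1)$. As $G-N$ is nef, $kG-(K_{V_j}+\Delta')$ is ample. By Nadel vanishing and Castelnuovo--Mumford regularity, the multiplier ideal of $(V_j,\Delta')$ twisted by $(k+d)G$ is globally generated. B\'ezout's inequality now gives $\deg S\le(k+d)^d\deg V_j$, which proves (c).
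\end{proof}

\begin{cor}\label{cor open}
Let $\mathcal X\to S$ be a flat projective morphism of varieties, and let $N$ be a line bundle on $\mathcal X$ that is nef on the geometric generic fiber. Then there is a dense open set $S^\circ\subset S$ with the following property. If $s\in S^\circ$ is a closed point and $\mathcal X_s$ carries a klt g-pair whose adjoint divisor is numerically equivalent to $aN_s$ for some $0<a\le1$, then $N_s$ is nef.
\end{cor}

\begin{proof}
Choose a relatively very ample $G$ with $G-N$ relatively ample, and let $v'$ be given by Proposition~\ref{prop nef}. The subvarieties of the fibers of degree at most $v'$ form a flat family over a scheme $\mathcal H$ of finite type over $S$. After shrinking $S$, every component of $\mathcal H$ dominates $S$. Let $\eta>0$ be rational. Then $N+\eta G$ is ample on the generic member of each component. By semicontinuity of $h^0$ it is big on every member. So $N$ is pseudo-effective on every member, and Proposition~\ref{prop nef} applies.
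\end{proof}

\subsection{Ample models in a bounded family}

In the next proposition there is no lower bound on the volume of $L$.

\begin{prop}\label{prop models}
Given positive integers $d,v$ and a rational number $0<\epsilon<1$, there is $v'$ with the following property. Assume that
\begin{enumerate}
\item $(W,\Sigma)$ is a log smooth projective pair of dimension $d$, with $\Sigma$ reduced;
\item $G$ is very ample and $P_1,\dots,P_k$ are nef Cartier divisors on $W$;
\item $k$, $G^d$, $\Sigma\cdot G^{d-1}$ and all $P_j\cdot G^{d-1}$ are at most $v$;
\item $L=K_W+\Delta+\sum a_jP_j$, where $0\le\Delta\le(1-\epsilon)\Sigma$ and $0\le a_j\le2$;
\item $\phi\colon W\dashrightarrow X$ is a weak minimal model of $L$ and $\phi_*L$ is ample.
\end{enumerate}
Then $\phi_*L\sim_\Rr\sum_{i=1}^nb_iN_i$, where $n\le v'$, $b_i>0$, and the $N_i$ are nef Cartier divisors on $X$ with $N_i\preceq v'G$.
\end{prop}

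\begin{proof}
The divisor $K_W+(d+1)G+P_j$ is free, by Kodaira vanishing and regularity, and it has bounded degree. So the data in (1) and (2) belong to finitely many families, up to linear equivalence of $G$ and the $P_j$. By Noetherian induction we may consider one family $\mathcal W\to S$, and we are free to shrink the variety $S$ and to make generically finite base changes. Thus we may assume that $S$ is smooth, that $(\mathcal W,\Sigma)$ is log smooth over $S$, and that the components of $\Sigma$ have irreducible fibers.

Call a closed point $s\in S$ \emph{relevant} if all $P_j$ are nef on $\mathcal W_s$. We may assume that there is one. Since ampleness is open, the $P_j$ are then nef on the geometric generic fiber $\overline W$. Let $\cQ$ be the polytope of coefficients described in (4).

We claim that if $s$ is relevant and $L_q$ is big on $\mathcal W_s$, then $L_q$ is pseudo-effective on $\overline W$. By approximation we may assume that $q$ is rational. For rational $\eta>0$, the divisor $\sum a_jP_j+\eta G$ is ample over a neighborhood of $s$. Replacing it by a general $\Qq$-linearly equivalent divisor, we obtain a klt pair that is log smooth over a neighborhood of $s$. Its log canonical volume is constant on the fibers \cite[Theorem~1.8]{HMX13}. So $L_q+\eta G$ is big on $\overline W$, and the claim follows.

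Apply Lemma~\ref{lem geo} to $\overline W$, whose ground field is isomorphic to $\Cc$. We obtain finitely many rational polytopes, each with a common weak minimal model. Choose $m$ such that, for every vertex $u$ of each polytope, the transform $D_u$ of $mL_u$ on the corresponding model is Cartier. Spread out these models, common resolutions and the $D_u$ over $S$. After shrinking $S$, each model restricts on every fiber to a birational contraction onto a normal variety, which is $L_u$-non-positive for the vertices $u$ of its polytope. If $s$ is relevant, then $\frac1mD_{u,s}$ is therefore the adjoint divisor of a klt g-pair. By Corollary~\ref{cor open}, after shrinking $S$ again, all $D_{u,s}$ are nef for all relevant $s$.

Now let $W=\mathcal W_s$, $L=L_q$ and $\phi$ be as in the statement. Since $L$ is big, $q$ lies in one of the polytopes. Let $\phi'\colon W\dashrightarrow X'$ be the fiber of the corresponding model, and write $q=\sum b_uu$ as a convex combination of vertices with all $b_u>0$. Then $\phi'$ is a weak minimal model of $L$, so it gives the same positive part as $\phi$. As $\phi_*L$ is ample, the induced map $\psi\colon X'\to X$ is a morphism, and
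\[
\psi^*\phi_*L\sim_\Rr\textstyle\sum_u\frac{b_u}{m}D_{u,s}.
\]
The birational morphism $\psi$ is of Fano type, and the nef Cartier divisors $D_{u,s}$ in this sum are numerically trivial over $X$. So $D_{u,s}\sim\psi^*N_u$ with $N_u$ nef and Cartier. Finally $N_u\preceq mL_u\preceq v'G$ for some $v'$ depending only on the family.
\end{proof}

\subsection{Decomposing ample divisors}

\begin{thm}\label{thm dec}
Given $d,r,l$, there is $v$ with the following property. Let $\pi\colon(X,B+\bM)\to(Z,A)$ be a $(d,r,l)$-fibration, and let $H$ be an $\Rr$-Cartier divisor that is ample over $Z$. Then there are nef Cartier divisors $N_1,\dots,N_n$ on $X$, with $n\le v$, such that
\begin{enumerate}
\item $H\sim_{\Rr,Z}\sum b_iN_i$ for some $b_i\ge0$;
\item $N=\sum N_i$ is very ample, $N-\pi^*A$ is ample, and $N^{\dim X}\le v$.
\end{enumerate}
\end{thm}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $d,r,l$. Put $e=\dim X$. We argue by induction on $d$, the case $e=0$ being trivial.

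It is enough to find boundedly many nef Cartier divisors $N_i$ satisfying (1), such that $N'=\pi^*A+\sum N_i$ has bounded volume. Indeed, $\sum N_i$ is then nef and ample over $Z$, so $N'$ is ample. By \eqref{eq pert} there is a klt pair $(X,\Delta)$ with $2N'-(K_X+\Delta)$ ample. By \cite[Theorem~1.1 and Lemma~1.2]{Kol93}, $mN'$ is very ample for some $m=m(d)\ge2$. So the divisors $m\pi^*A,mN_1,\dots,mN_n$ satisfy (1) and (2).

\medskip
{\bf Case 1.} $\dim X=\dim Z$.

We construct birational morphisms $X=X_0\to X_1\to\dots\to X_n=Z$ and divisors $H_i$ on $X_i$ that are ample over $Z$, starting with $H_0=H$. Suppose that $X_i\ne Z$. The fibration $X_i\to Z$ is of Fano type. Theorem~\ref{thm ft}, applied with the polarization $2A$, gives a very ample divisor $G_i$ on $X_i$ of bounded degree with $A\preceq G_i$. Let $\tau_i>0$ be the largest number such that $H_i-\tau_iG_i$ is nef over $Z$. This divisor is semiample but not ample over $Z$. Let $X_i\to X_{i+1}$ be the contraction that it defines, and let $H_{i+1}$ be the relatively ample divisor to which it descends.

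The Picard number drops at each step, and $\rho(X)$ is bounded because $G_0$ has bounded degree. So $n$ is bounded. The pullbacks of the $G_i$ to $X$ satisfy (1). Since $A^{e-1}\cdot G_i\le G_i^e$, \eqref{eq siu} gives $G_i\preceq cA$ with $c$ bounded. Hence $\vol(N')$ is bounded.

\medskip
{\bf Case 2.} $\dim X>\dim Z$.

\emph{Step 1. The fibration defined by $H$.}
Adding a multiple of $\pi^*A$, we may assume that $H$ is ample. Let $\mu\colon(\widetilde X,\widetilde B+\bM)\to X$ be a terminal model. The general fiber of $\widetilde X\to Z$ is terminal and uniruled, so $K_{\widetilde X}$ is not pseudo-effective over $Z$. Let $\tau>0$ be the smallest number such that $K_{\widetilde X}+\tau\mu^*H$ is pseudo-effective over $Z$.

The nef and big divisor $\tau\mu^*H$ is $\Rr$-linearly equivalent to a klt boundary. By \cite{BCHM10}, an MMP for $K_{\widetilde X}+\tau\mu^*H$ over $Z$ ends with a model $Y_1$ and a fibration $Y_1\to T$ over $Z$. On $Y_1$ this divisor is $\Rr$-linearly equivalent to the pullback of a divisor $H_T$ on $T$ that is ample over $Z$. It is not big over $Z$, so $\dim T<e$. Also $-K_{Y_1}$ is big over $T$, so $Y_1\to T$ is of Fano type.

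Let $g\colon Y\to T$ be the ample model of $-K_{Y_1}$ over $T$. Then $\widetilde X\dashrightarrow Y$ is a birational contraction, $(Y,B_Y+\bM)\to(Z,A)$ is a $(d,r,l)$-fibration, and $g$ is of Fano type.

\emph{Step 2. A bounded log smooth model.}
The fibration $T\to Z$ is rationally connected. By Theorem~\ref{thm cbf}, it underlies a $(d-1,r,l')$-fibration with $l'$ bounded. (This is trivial if $T$ is a point.) By induction there are boundedly many nef Cartier divisors $N^T_1,\dots,N^T_k$ on $T$ such that
\[
H_T\sim_{\Rr,Z}\textstyle\sum_{j=1}^kb_jN_j^T,\qquad b_j\ge0,
\]
and such that $A_T=\sum N^T_j$ satisfies (2). Theorem~\ref{thm ft}, applied to $Y\to(T,A_T)$, gives a very ample divisor $A_Y$ of bounded degree with $A_Y-g^*A_T$ ample.

The adjoint divisor of $(Y,B_Y+\bM+\overline{A_Y})$ is ample, of volume at most $(2A_Y)^e$. Let $(W,\Sigma)$ and $G$ be given by Theorem~\ref{thm descent}. Both $\bM$ and $\overline{A_Y}$ descend to $W$. In particular $W\to Y$ is a morphism. The crepant boundary $B_W$ satisfies $B_W\le(1-\frac1l)\Sigma$.

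Let $F$ be a prime divisor on $\widetilde X$ that is exceptional over $W$. Then
\[
1\ge a(F,X,B+\bM)\ge a(F,W,\Sigma)+\tfrac1l\mult_F\Sigma .
\]
The non-negative integers $a(F,W,\Sigma)$ and $\mult_F\Sigma$ have sum $a(F,W,0)\ge2$. So $a(F,W,\Sigma)=0$ and $\mult_F\Sigma\le l$. All such divisors are extracted by boundedly many blow-ups of strata. We perform these blow-ups, replace $\Sigma$ by its reduced total transform, and choose a new $G$, keeping the numbers in Theorem~\ref{thm descent}(3) bounded.

Now $\widetilde\phi\colon W\dashrightarrow\widetilde X$ is a birational contraction. Its exceptional divisors are exceptional over $Y$, so they lie in $\Sigma$. By \eqref{eq siu}, $A_Y\preceq cG$ with $c$ bounded. So $A_Y^{e-1}\cdot G$ is bounded, and \eqref{eq siu} gives $G\preceq c'A_Y$ with $c'$ bounded.

\emph{Step 3. Recovering $X$ from $W$.}
Put $P_0=l\bM_W$, and let $P_1,\dots,P_k,P_{k+1}$ be the pullbacks to $W$ of $N_1^T,\dots,N_k^T,A$. These are nef Cartier divisors of bounded $G$-degree, since $P_j\preceq A_Y$ for $j\ge1$. By Step~1,
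\[
K_{\widetilde X}+\tau\mu^*H\sim_{\Rr,Z}E+\textstyle\sum_{j=1}^kb_j\widetilde\phi_*P_j,
\]
where $E\ge0$ is exceptional over $Y$. Let $\Theta$ be the strict transform of $\widetilde B+E$ on $W$. It is supported in $\Sigma$. For $b_{k+1}\ge0$ put
\[
H_W=\Theta+\bM_W+\textstyle\sum_{j=1}^{k+1}b_jP_j .
\]
Since $-K_{\widetilde X}\sim_{\Qq,Z}\widetilde B+\bM_{\widetilde X}$, we have $\widetilde\phi_*H_W\sim_\Rr\mu^*H'$ for some $H'\sim_{\Rr,Z}\tau H$. Take $b_{k+1}$ so large that $H'$ is ample.

Let $\Delta_0$ be the strict transform of $\widetilde B$ plus $1-\frac1{2l}$ times the sum of the $\widetilde\phi$-exceptional prime divisors. Then $\Delta_0-B_W$ is effective, and its components are exactly these exceptional divisors. For $\eta>0$ put
\[
L=K_W+\Delta_0+\bM_W+\eta H_W\sim_\Rr P_{k+1}+(\Delta_0-B_W)+\eta H_W .
\]
Then $\widetilde\phi_*L\sim_\Rr\mu^*(\pi^*A+\eta H')$ is nef. On a common resolution $\alpha\colon U\to W$, $\beta\colon U\to\widetilde X$ we have
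\[
\alpha_*(\alpha^*L-\beta^*\widetilde\phi_*L)=\Delta_0-B_W+\eta E',
\]
where $E'$ is $\widetilde\phi$-exceptional and independent of $\eta$. This is effective for small $\eta$, and then $\alpha^*L\ge\beta^*\widetilde\phi_*L$ by the negativity lemma. So $\phi=\mu\circ\widetilde\phi\colon W\dashrightarrow X$ is a weak minimal model of $L$, and $\phi_*L\sim_\Rr\pi^*A+\eta H'$ is ample.

For small $\eta$, the divisor $L$ also has the form required in Proposition~\ref{prop models}, with $\epsilon=\frac1{2l}$. We have no control of $\eta$, but the constant in that proposition does not depend on it. We obtain boundedly many nef Cartier divisors $N_i$ on $X$ satisfying (1), with $N_i\preceq v'G$ and $v'$ bounded. Hence
\begin{equation}\label{eq dom}
N_i\preceq c'v'A_Y .
\end{equation}
As $\pi^*A\preceq A_Y$, the volume of $N'$ is bounded.
\end{proof}

The model $Y$ in this proof depends only on $X$ and $H$. This gives an equivariant version.

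\begin{prop}\label{prop equiv}
In Theorem~\ref{thm dec}, assume that $Z$ is a point. Let $\Gamma$ be a group of automorphisms of the scheme $X$, not necessarily $\Cc$-linear, that fixes the numerical class of $H$. Then, for a larger $v$ independent of $\Gamma$, the $N_i$ can be chosen so that $\Gamma$ fixes the numerical class of $N$.
\end{prop}

\begin{proof}
We follow Case 2 of the previous proof. All varieties there are now rationally connected, so numerical and $\Rr$-linear equivalence agree.

Let $U$ be any resolution of $\widetilde X$, and let $H_U$ be the pullback of $H$. Since $\widetilde X$ is terminal, $\tau$ is the pseudo-effective threshold on $U$, and $(T,H_T)$ is the ample model of $K_U+\tau H_U$. Moreover, a prime divisor of $U$ survives on $Y_1$ if and only if it is not in the negative part of $K_U+\tau H_U$. These descriptions do not involve the choice of $\widetilde X$ or of the MMP. So $\Gamma$ acts on $T$ and fixes the class of $H_T$, and it acts on $Y_1$ by isomorphisms in codimension one. Hence it acts on the relative anticanonical model $Y$.

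By induction we may take the class of $A_T$ to be invariant. The fibrations $Y\to(T,A_T)$ are bounded, and $-K_Y$ is ample over $T$ with bounded Cartier index. By Noetherian induction we may therefore take $A_Y=-mK_Y+m'g^*A_T$ with $m,m'$ bounded. This class is invariant, so \eqref{eq dom} also holds for $\gamma^*N_i$, for every $\gamma\in\Gamma$.

The image of $\Gamma$ in $\mathrm{GL}(N^1(X)_\Rr)$ preserves a lattice. It also preserves $\{D\mid H\pm D\text{ are nef}\}$, which is a compact neighborhood of $0$. So the image is finite. Its order is bounded by Minkowski's theorem, because $\rho(X)$ is bounded by Theorem~\ref{thm dec}. Replace the list $(N_i)$ by the list $(\gamma^*N_i)$, where $\gamma$ runs through representatives of this image. The new sum has invariant class and bounded volume, and we conclude as at the start of the proof of Theorem~\ref{thm dec}.
\end{proof}

\subsection{The rational quotient}

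Let $X$ be a normal projective variety, and let $X\dashrightarrow R$ be induced by the maximal rationally connected fibration of a resolution, with $R$ smooth and projective. Then $R$ is not uniruled \cite{GHS03}, so $K_R$ is pseudo-effective \cite{BDPP13}. The closures of the general fibers define a rational map $R\dashrightarrow\Chow(X)$. We let $R(X)$ be the normalization of the closure of its image. The next statement is a consequence of the structure theorems in \cite{MW21,HP19}, and it may be known to experts.

\begin{prop}\label{prop mrc}
Let $(X,B)$ be a projective klt pair such that $B$ is a $\Qq$-divisor and $-(K_X+B)$ is nef. Then $X\dashrightarrow R(X)$ is an equidimensional rationally connected fibration. Moreover $R(X)$ has canonical singularities and $K_{R(X)}\sim_\Qq0$.
\end{prop}

\begin{proof}
By \cite[Theorem~1.1]{MW21}, there are a finite cover $\nu\colon X'\to X$ and a locally trivial fibration $X'\to Y'$ with rationally connected fibers, where $Y'$ is klt and $K_{Y'}\equiv0$. By \cite[Theorem~1.5]{HP19}, after a finite base change we have $Y'=T\times\prod Y_j$. Here $T$ is an abelian variety and the $Y_j$ are irreducible Calabi--Yau or symplectic varieties. Their reflexive cotangent sheaves are stable of slope $0$ and of rank at least $2$ \cite[Proposition~8.20]{GKP16}.

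As $R$ is not uniruled, $X'\dashrightarrow R$ factors through a dominant map $h\colon Y'\dashrightarrow R$. The saturation $\mathcal E$ of $h^*\Omega_R$ in $\Omega^{[1]}_{Y'}$ has pseudo-effective determinant. On a very general slice $Y_j\times\{\mathrm{pt}\}$, the sheaf $\Omega^{[1]}_{Y'}$ is the sum of $\Omega^{[1]}_{Y_j}$ and a trivial sheaf. There $\mathcal E$ has non-negative slope, so it is a direct summand, and it respects this decomposition. It follows that $\mathcal E$ is the sum of the cotangent sheaves of some factors $Y_j$, $j\in J$, and of a subsheaf of the trivial sheaf $\Omega_T$. The latter has non-negative slope, so it is constant.

Since the fibers of $h$ are algebraic, $h$ is thus the composite of a projection
\[
Y'\to Y''=T/T_0\times\textstyle\prod_{j\in J}Y_j
\]
and a generically finite map $Y''\dashrightarrow R$, for some abelian subvariety $T_0\subset T$.

The fibration $X'\to Y''$ is equidimensional, and $\nu$ maps its general fiber onto the closure of a general fiber of $X\dashrightarrow R$. So the cycles $\nu_*[X'_y]$, for $y\in Y''$, are exactly the cycles parametrized by $R(X)$, multiplied by a fixed integer. As $\nu$ is finite, only finitely many of them pass through any point of $X$. So the normalized universal family over $R(X)$ is finite and birational over $X$, and hence equal to $X$. This proves the first assertion.

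Apply Theorem~\ref{thm cbf}(2) with $\bM=\overline{-(K_X+B)}$. It gives a klt g-pair on $R(X)$ with numerically trivial adjoint divisor. On a terminal model $\widetilde R$ of this g-pair, $-K_{\widetilde R}$ is pseudo-effective. So is $K_{\widetilde R}$, because $\widetilde R$ is not uniruled. Hence $K_{\widetilde R}\equiv0$, and so $K_{\widetilde R}\sim_\Qq0$ \cite{Kaw85}. The second assertion follows.
\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm rel}]
Put $P=\pi^*A-(K_X+B+\bM_X)$. Then $(X,B+\bM+\overline P)\to(Z,A)$ is a $(d,r,l)$-fibration. Theorem~\ref{thm dec}, applied to any ample divisor, gives a very ample divisor $N$ of bounded degree with $N-\pi^*A$ ample.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor conj}]
By Theorem~\ref{thm rel}, it suffices to show that a bounded multiple of $K_X+B+\bM_X$ is linearly equivalent to the pullback of a Cartier divisor on $Z$. This property does not change if we pass to a crepant birational model over $Z$. We use induction on $d$, following the proof of \cite[Corollary~3.4]{HJ22}. If $\pi$ is of Fano type, then $X$ is bounded by Theorem~\ref{thm ft}. So a bounded multiple of the adjoint divisor is Cartier, and it descends to $Z$.

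Otherwise $\dim X>\dim Z$, and we may assume that $X$ is $\Qq$-factorial. Suppose that $K_X$ is pseudo-effective over $Z$. By \cite[Lemma~3.5]{HJ22}, a general fiber $F$ satisfies $B|_F=0$ and $K_F\equiv0$, and some divisor $E_0$ over $X$ that dominates $Z$ has $a(E_0,X,B+\bM)=a(E_0,X,B)<1$. The index of $K_F$ is bounded \cite[Corollary~1.8]{Bir23}, so this log discrepancy has bounded denominator. After extracting $E_0$ and enlarging $l$, we may therefore assume that $K_X$ is not pseudo-effective over $Z$.

A $K_X$-MMP over $Z$ now gives a Mori fiber space $g\colon Y\to T$. If $T$ is a point, we are in the first case. If not, let $l'$, $\delta$ and $(T,D+\bN)$ be given by Theorem~\ref{thm cbf}(1). Let $P$ be a prime divisor on $T$. The lc threshold of $g^*P$ over the generic point of $P$ is $1-\mult_PD\ge\delta$. So a component of $g^*P$ that dominates $P$ has multiplicity $m\le1/\delta$. The linear equivalence in Theorem~\ref{thm cbf} shows that $l'm\mult_PD$ is an integer. Thus $D$ has bounded denominators, and the induction hypothesis applies to $(T,D+\bN)\to(Z,A)$.
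\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Suppose that the $R(X)$ are bounded, and choose very ample divisors $A$ of bounded degree on them. By Proposition~\ref{prop mrc}, Theorem~\ref{thm rel} applies to $X\to(R(X),A)$ with $\bM=0$. So $\mathcal P$ is bounded.

Conversely, suppose that $\mathcal P$ is bounded. By Noetherian induction it is enough to treat the general fibers of one family $\mathcal X\to S$ of normal varieties, up to a generically finite base change. The maximal rationally connected fibration of a resolution of the geometric generic fiber spreads out to a map $\mathcal X\dashrightarrow\mathcal R$, with $\mathcal R$ smooth and projective over $S$. Uniruledness and rational connectedness are constant in smooth projective families \cite[IV.1.10 and IV.3.11]{Kol96}. So this map restricts to the maximal rationally connected fibration on a general fiber. Take the closure of the image of $\mathcal R$ in $\Chow(\mathcal X/S)$ and normalize it. Its fiber over a general point $s$ is $R(\mathcal X_s)$.
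\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm field}]
We may assume that $k$ is finitely generated over $\Qq$ and that $\bar k\subset\Cc$. Let $H$ be an ample divisor defined over $k$. Apply Proposition~\ref{prop equiv} to $X_\Cc$, with $\bM=\overline{-(K_{X_\Cc}+B)}$ and $\Gamma=\operatorname{Aut}(\Cc/k)$. We get a very ample divisor $N$ of bounded degree whose numerical class is invariant.

Since $X_\Cc$ is normal and rationally connected, $\Pic(X_\Cc)$ embeds in $N^1(X_\Cc)_\Rr$ and equals $\Pic(X_{\bar k})$. So $N$ defines a Galois invariant element of $\Pic(X_{\bar k})$. Its linear system embeds $X$ in a Severi--Brauer variety over $k$ of dimension $h-1$, where $h=h^0(N)\le N^d+d$. The anticanonical bundle of this variety restricts to a very ample line bundle on $X$ of degree $h^dN^d$, which is bounded.
\end{proof}

\end{document}
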